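\documentclass{article}
\usepackage[margin=1in,a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\dom}{\operatorname{dom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{assump}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Spectral convergence of Hodge Laplacians under a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
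\maketitle

\begin{abstract}
We prove that the eigenvalues of the Hodge Laplacian converge, in every degree, along noncollapsing Gromov--Hausdorff convergent sequences of closed manifolds with sectional curvature bounded below. The same holds under a lower Ricci bound and linear local contractibility. The limit operator is intrinsic and has compact resolvent. The main tool is a homotopy formula that approximates differential forms by Whitney forms, with constants independent of the injectivity radius.
\end{abstract}

\tableofcontents

\section{Introduction}

A basic problem in the convergence theory of Riemannian manifolds is to decide which spectral invariants pass to a singular limit. For the Laplacian on functions, Fukaya~\cite{Fuk87} conjectured that the eigenvalues are continuous under a lower Ricci bound, and Cheeger and Colding~\cite{CC00} proved it. Shioya~\cite{Shi01} treated noncollapsing Alexandrov spaces. Kuwae and Shioya~\cite{KS03} then expressed such results as Mosco convergence of quadratic forms on varying Hilbert spaces.

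\medskip

Much less is known about the Hodge Laplacian on $p$-forms, whose quadratic form is
\begin{equation}\label{E:Q}
Q(\alpha)=\|d\alpha\|^2+\|d^*\alpha\|^2 .
\end{equation}
Collapsing can create small eigenvalues~\cite{CoCo90}, so we keep the volume bounded below. With two-sided sectional curvature bounds, convergence then follows from Cheeger--Gromov compactness and Dodziuk's theorem~\cite{Dod82} that the eigenvalues depend continuously on the metric in $C^0$. With two-sided Ricci bounds, Honda~\cite{Hon17} proved convergence for $p=1$. Under a lower sectional curvature bound alone, Lott~\cite{Lot18} obtained upper bounds for the eigenvalues and constructed a differential form Laplacian on Alexandrov spaces. He showed that it has compact resolvent if the space satisfies a conjectural local bi-Lipschitz condition. To our knowledge, convergence of the spectrum in this setting has remained open. The Bochner formula gives no control for $2\le p\le n-2$, and the homeomorphisms in Perelman's stability theorem~\cite{Kap07} do not act on $L^2$ forms.

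\medskip

The present paper settles this problem. Theorem~\ref{T:sec} states that if closed $n$-manifolds with sectional curvature at least $-1$ converge without collapse to a compact space $X$, then Lott's Laplacian on $X$ has discrete spectrum, and every Hodge eigenvalue in every degree converges to the corresponding eigenvalue of $X$. This is deduced from Theorem~\ref{T:main}, which gives norm resolvent convergence under a lower Ricci bound and linear local contractibility. The contractibility cannot be omitted, even for Ricci-flat manifolds. Alexandrov spaces that are not limits of manifolds are not treated.

\medskip

The proof replaces a form by a combination of Whitney forms~\cite{Whi57} built from a partition of unity at a fixed scale $r$. Such combinations converge strongly along the sequence. The replacement commutes with $d$ and is chain homotopic to the identity through an operator of norm $O(r)$. This identifies the domain of the limit and also yields compactness. For functions, averaging with a partition of unity is used for these two purposes in~\cite{AB23}. Whitney forms entered spectral approximation in~\cite{DP76}; see also~\cite{Man08} for discretization under bounded geometry, and~\cite{AFW10} for the role of bounded cochain maps. Since no uniform charts are available here, the bounds come from Poincar\'e duality and from the finiteness of local combinatorial patterns. The idea of extracting analytic estimates from local contractibility and volume growth is due to Semmes~\cite{Sem96}, who obtained Poincar\'e inequalities for functions in this way.

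\medskip

Section~\ref{S:setup} fixes the setting and defines the limit operator. Section~\ref{S:main} states the main result and proves it in several steps. The homotopy formula, Theorem~\ref{T:homotopy}, is established in Subsection~\ref{SS:homotopy}, and the passage to the limit occupies Subsections~\ref{SS:compact} and~\ref{SS:Mosco}. Section~\ref{S:sec} identifies the limit with Lott's operator and ends with the counterexample for Ricci bounds.

\medskip

\textbf{Notation:} The distance between $x$ and $y$ is $|xy|$, and balls are open. The symbols $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2$, and $\wto$ denotes weak convergence. The letter $\delta$ is reserved for the simplicial coboundary. Unless stated otherwise, the constants $c,C>0$ depend only on the data $n,D,v,\Lambda$ introduced below.

\section{Definitions and setup}\label{S:setup}

\subsection{Manifolds and their limits}

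Fix $n\ge2$, $D,v>0$ and $\Lambda\ge2$. Let $\cM$ be the class of closed connected smooth Riemannian $n$-manifolds, orientable or not, that satisfy the following.

\begin{assump}\label{A:main}
We have $\Ric\ge-(n-1)$, $\diam M\le D$ and $\vol M\ge v$. Moreover,
\begin{equation}\label{E:LC}
B(x,\rho)\text{ is contractible inside }B(x,\Lambda\rho)\quad\text{for all }x\in M,\ 0<\rho\le1/\Lambda.\tag{LC}
\end{equation}
\end{assump}

The Bishop--Gromov inequality gives
\begin{equation}\label{E:AR}
c\rho^n\le\vol B(x,\rho)\le C\rho^n,\qquad 0<\rho\le1 .
\end{equation}

\begin{remark}\label{R:GP}
By Grove and Petersen~\cite{GP88}, a closed $n$-manifold with sectional curvature at least $-1$, diameter at most $D$ and volume at least $v$ satisfies~\eqref{E:LC} with $\Lambda=\Lambda(n,D,v)$.
\end{remark}

Throughout, $M_i\in\cM$ converges to a compact space $X$ in the Gromov--Hausdorff sense, and all these spaces are isometrically embedded in one compact metric space. By~\cite{CC97,CC00}, the volume measures converge weakly to the Hausdorff measure $\mathcal H^n$ on $X$. Furthermore, $X$ has a measurable Riemannian cotangent bundle of rank $n$, spanned by the differentials of Lipschitz functions, and $|df|$ is almost everywhere the pointwise Lipschitz constant of $f$.

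We write $L^2\Omega^p$ for the square integrable $p$-forms and $L^2\Omega=\bigoplus_pL^2\Omega^p$. A \emph{Lipschitz form} is a finite sum
\begin{equation}\label{E:Lipform}
\alpha=\sum f_0\,df_1\wedge\dots\wedge df_p
\end{equation}
with Lipschitz functions $f_j$. Lipschitz forms are bounded, and they are dense in $L^2\Omega(X)$.

\subsection{Convergence of functions and forms}

We say that Lipschitz functions $f_i$ on $M_i$ \emph{converge strongly} to $f$ on $X$ if their Lipschitz constants are bounded, $f_i\to f$ uniformly, and $\|df_i\|\to\|df\|$. For example, distance functions from converging points converge strongly, since their differentials have norm one almost everywhere. Let $h_t$ denote the heat semigroup on functions. We use two known facts; see~\cite[Section 5]{AH17} and~\cite{Hon15}.

\begin{enumerate}[label=(F\arabic*)]
\item If $f_i\to f$ and $g_i\to g$ strongly, then $\langle df_i,dg_i\rangle\to\langle df,dg\rangle$ strongly in $L^1$. As these functions are uniformly bounded, the integral of any continuous function of finitely many quantities $f_i$ and $\langle df_i,dg_i\rangle$ converges to the corresponding integral on $X$.
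\item If $f_i\to f$ uniformly with bounded Lipschitz constants, then $h_tf_i\to h_tf$ strongly for each $t>0$. Also $\operatorname{Lip}(h_tf_i)\le e^{(n-1)t}\operatorname{Lip}(f_i)$.
\end{enumerate}

Every Lipschitz function $f$ on $X$ is a strong limit. Indeed, extend it to the ambient space, restrict it to $M_i$, and apply $h_{t(i)}$ with $t(i)\to0$ slowly enough. By (F1) and the chain rule, smooth functions of finitely many strongly convergent sequences converge strongly.

An \emph{admissible sequence} $\alpha_i$ for the form~\eqref{E:Lipform} is obtained by replacing each $f_j$ with a sequence that converges strongly to it. Inner products of wedge products are determinants of inner products, so (F1) gives
\begin{equation}\label{E:adm}
(\alpha_i,\beta_i)\to(\alpha,\beta),\qquad\|\alpha_i\|_{L^1}\to\|\alpha\|_{L^1}
\end{equation}
for admissible sequences.

\begin{lem}\label{L:unitary}
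There are degree-preserving unitary maps $U_i\colon L^2\Omega(M_i)\to L^2\Omega(X)$ such that $U_i\alpha_i\to\alpha$ in norm for every admissible sequence.
\end{lem}

\begin{proof}
Fix $0\le p\le n$. Choose an orthonormal basis $(e_j)$ of $L^2\Omega^p(X)$ made of Lipschitz forms, and admissible sequences $e_{j,i}$. Let $m(i)\to\infty$ so slowly that $e_{1,i},\dots,e_{m(i),i}$ are independent. Apply the Gram--Schmidt process to them, complete the result to an orthonormal basis, and let $U_i$ send this basis to $(e_j)$. By~\eqref{E:adm}, $U_ie_{j,i}\to e_j$ for each $j$. For any admissible sequence, \eqref{E:adm} now gives $U_i\alpha_i\wto\alpha$ and $\|U_i\alpha_i\|\to\|\alpha\|$.
\end{proof}

From now on we identify $L^2\Omega(M_i)$ with $L^2\Omega(X)$ through $U_i$.

\begin{lem}\label{L:test}
There is a dense subspace $\mathcal T\subset L^2\Omega(X)$ such that every $\tau\in\mathcal T$ has a smooth admissible sequence $\tau_i$ with $C_\tau:=\sup_i\|d^*\tau_i\|<\infty$.
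\end{lem}

\begin{proof}
Let $\mathcal T$ consist of the forms~\eqref{E:Lipform} in which each function is of the type $h_tf$, with $f$ Lipschitz and $t>0$. It is dense because, as $t\to0$, $h_tf\to f$ uniformly and $dh_tf\to df$ in $L^2$ with a uniform bound. Use the approximations $g_i=h_tf_i$ from (F2). They satisfy $\|\Delta g_i\|\le\|f_i\|/t$, and the Bochner formula gives
\[
\|\operatorname{Hess}g_i\|^2\le\|\Delta g_i\|^2+(n-1)\|dg_i\|^2 .
\]
Hence $\nabla\tau_i$, and therefore $d^*\tau_i$, is bounded in $L^2$.
\end{proof}

\subsection{The Hodge Laplacian and Mosco convergence}

For $\alpha$ as in~\eqref{E:Lipform}, put $d\alpha=\sum df_0\wedge\dots\wedge df_p$. If $\alpha_i$ is admissible for $\alpha$, then $d\alpha_i$ is admissible for this expression. Thus
\[
|(d\alpha,\tau)|=\lim_i|(\alpha_i,d^*\tau_i)|\le C_\tau\|\alpha\|,\qquad\tau\in\mathcal T .
\]
It follows that $d\alpha$ depends only on $\alpha$ and that $d$ is closable.

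\begin{defn}
The exterior derivative on $X$ is the closure of $d$ on Lipschitz forms, again denoted by $d$. The Hodge Laplacian $\Delta_X$ is the self-adjoint operator associated with the form $Q_X$ given by~\eqref{E:Q} on $\dom d\cap\dom d^*$.
\end{defn}

This definition depends only on the metric space $X$. On $M_i$ it gives the usual objects, denoted by $Q_i$ and $\Delta_i$. Since $d\circ d=0$, the operator $d+d^*$ is self-adjoint on $\dom d\cap\dom d^*$ and its square is $\Delta$; see~\cite{BL92}. When the spectrum on $p$-forms is discrete, we list it as $\lambda^p_1\le\lambda^p_2\le\cdots$, with multiplicities and including zero. Quadratic forms are extended by $+\infty$ outside their domains.

\begin{defn}
The forms $Q_i$ \emph{Mosco converge} to $Q_X$ if
\begin{enumerate}[label=(\alph*)]
\item $Q_X(\alpha)\le\liminf_iQ_i(\alpha_i)$ whenever $\alpha_i\wto\alpha$;
\item every $\alpha$ is the norm limit of a sequence $\alpha_i$ with $\limsup_iQ_i(\alpha_i)\le Q_X(\alpha)$.
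\end{enumerate}
\end{defn}

\section{Hodge Laplacians on limit spaces as Mosco limits}\label{S:main}

\subsection{Main result}

\begin{theorem}\label{T:main}
Let $M_i\in\cM$ converge to $X$, and let $0\le p\le n$. Then:
\begin{enumerate}[label={\rm(\roman*)}]
\item $\Delta_X$ has compact resolvent;
\item $Q_i$ Mosco converges to $Q_X$, and $(\Delta_i+1)^{-1}\to(\Delta_X+1)^{-1}$ in operator norm;
\item $\lambda^p_k(M_i)\to\lambda^p_k(X)$ for every $k\ge1$;
\item for large $i$, the space of harmonic $p$-forms on $X$ has dimension $b_p(M_i)$;
\item $\sum_ke^{-t\lambda^p_k(M_i)}\to\sum_ke^{-t\lambda^p_k(X)}<\infty$ for every $t>0$.
\end{enumerate}
\end{theorem}

The next three subsections concern a single manifold $M\in\cM$. The construction of the homotopy formula uses only~\eqref{E:LC} and~\eqref{E:AR}.

\subsection{Preliminary: Whitney forms}\label{SS:Whitney}

Let $\cK$ be a finite simplicial complex, realized with barycentric coordinates $t_a$. We write $C^q(\cK)$ for its real alternating cochains, $|c|$ for the maximum norm, and $C^{-1}=0$. The Whitney form of $c\in C^q(\cK)$ is
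\[
\omega_c=\sum c(a_0,\dots,a_q)\,t_{a_0}\,dt_{a_1}\wedge\dots\wedge dt_{a_q},
\]
where the sum runs over ordered $q$-simplices. On each simplex $d\omega_c=\omega_{\delta c}$. Moreover $\int_\sigma\omega_c=c(\sigma)$, and $c\mapsto\omega_c$ commutes with pullback by simplicial maps~\cite{Whi57}.

For a Lipschitz map $\Phi\colon M\to\cK$ we abbreviate $\Phi^*\omega_c$ to $\Phi^*c$. This is a Lipschitz form, and $d\Phi^*c=\Phi^*\delta c$. Indeed, a nonnegative coordinate of $\Phi$ has zero differential almost everywhere on its zero set, so the identity can be checked in the simplex carrying $\Phi(x)$.

Call $\Phi$ and $\Phi'$ \emph{contiguous} if $\Phi(x)$ and $\Phi'(x)$ lie in a common simplex for every $x$. Integrating along the homotopy $(1-t)\Phi+t\Phi'$ gives a linear map $H$ from $q$-cochains to Lipschitz $(q-1)$-forms with
\begin{equation}\label{E:prism}
\Phi'^*c-\Phi^*c=dHc+H\delta c .
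\end{equation}
Suppose that the coordinates of both maps are $C/\rho$-Lipschitz and that at most $C$ of them are nonzero at any point. Then almost everywhere
\begin{equation}\label{E:Wbound}
|\Phi^*c|(x)\le C\rho^{-q}|c|_x,\qquad|Hc|(x)\le C\rho^{1-q}|c|_x,
\end{equation}
where $|c|_x$ is the maximum of $|c(\sigma)|$ over the faces $\sigma$ of the smallest simplex containing $\Phi(x)$ and $\Phi'(x)$.

An \emph{$r$-net} is a set $V\subset M$ whose points are at least $r/2$ apart and whose $r$-balls cover $M$. Its complex $N$ consists of the subsets of $V$ of diameter at most $6r$. Fix a smooth $\eta\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[3/2,\infty)$. The functions
\begin{equation}\label{E:partition}
\varphi_a(x)=\frac{\eta(|ax|/r)}{\sum_{b\in V}\eta(|bx|/r)},\qquad a\in V,
\end{equation}
are $C/r$-Lipschitz by~\eqref{E:AR}, and they are the coordinates of a map $\Phi\colon M\to N$.

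For $r$ small, there is a chain map $g$ from the oriented chains of $N$ of dimension at most $n+1$ to the real smooth singular chains of $M$ such that
\begin{equation}\label{E:g}
g(a)=a,\qquad g(\sigma)\text{ lies within distance }\Lambda_1r\text{ of each vertex of }\sigma,
\end{equation}
where $\Lambda_1=\Lambda_1(n,\Lambda)$. It is defined by induction on the dimension: the reduced cycle $g(\partial\sigma)$ lies in a ball of radius comparable to $r$, and by~\eqref{E:LC} it bounds in the ball $\Lambda$ times larger.

\subsection{Cocycles with uniform bounds}\label{SS:cocycles}

In this subsection $M$ is oriented. Put $\kappa=1/(2\Lambda_1+12)$ and $r_k=\kappa^kr$. Starting from a given $r$-net $V_0$, choose $r_k$-nets $V_k$, with complexes $N_k$ and chain maps $g_k$. Let $\Phi_0$ be given by~\eqref{E:partition}. For $k\ge1$, let $\Phi_k\colon M\to N_k$ be given by a \emph{smooth} $C/r_k$-Lipschitz partition of unity $(\varphi_a)$ with $\operatorname{supp}\varphi_a\subset B(a,2r_k)$, obtained by smoothing~\eqref{E:partition}.

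Choose maps $s\colon V_{k+1}\to V_k$ that move points by less than $r_k$. They are simplicial from $N_{k+1}$ to $N_k$, and $s\circ\Phi_{k+1}$ is contiguous to $\Phi_k$. By~\eqref{E:prism},
\begin{equation}\label{E:refine}
\Phi_{k+1}^*s^*c-\Phi_k^*c=dG_kc+G_k\delta c
\end{equation}
for operators $G_k$ that obey~\eqref{E:Wbound} with $\rho=r_k$. In particular, the \emph{integral} $\int_M\Phi_k^*c$ of an $n$-cocycle is unchanged by $s^*$.

A cochain is \emph{supported in} a ball if it vanishes on every simplex having a vertex outside that ball. Below, $r$ is taken so small that~\eqref{E:LC} applies to all balls that occur.

\begin{lem}\label{L:unit}
For $k\ge1$ and $x\in M$ there is a cocycle $c\in C^n(N_k)$ of integral one, supported in $B(x,Cr_k)$, with $|c|\le C$.
\end{lem}

\begin{proof}
Take a smooth triangulation $T$ of $M$ of mesh less than $r_k$, with fundamental cycle $[T]$. Send each vertex to a point of $V_k$ at distance less than $r_k$. This defines a simplicial map $u\colon T\to N_k$ contiguous to $\Phi_k$. By~\eqref{E:prism}, the integral of an $n$-cocycle $c$ equals $c(u_*[T])$. In particular, it is an integer when $c$ is integer valued.

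The chain map $g_ku_*$ is chain homotopic to the inclusion of the chains of $T$ into the singular chains. The homotopy is built by the same induction as in~\eqref{E:g}. Hence $g_ku_*[T]$ represents the fundamental class. If $\zeta$ is a smooth $n$-form of integral one supported in $B(x,r_k)$, then $\sigma\mapsto\int_{g_k\sigma}\zeta$ is therefore a cocycle of integral one supported in $B=B(x,(\Lambda_1+1)r_k)$.

The cocycles supported in $B$ are the solutions of a linear system with coefficients $0,\pm1$, whose size is bounded by~\eqref{E:AR}. So they have a basis of integer cocycles of norm at most $C$. One of these has a nonzero integral, necessarily of absolute value at least one. Divide it by its integral.
\end{proof}

\begin{lem}\label{L:fill}
For every $L\ge1$ there is $L'$, depending only on $L$ and the data, such that the following holds if $r\le1/L'$. Let $k\ge1$ and $0\le q\le n$. Let $c\in C^q(N_k)$ be a cocycle supported in $B(x,Lr_k)$, of integral zero if $q=n$. Then $s^*c=\delta b$ for some $b\in C^{q-1}(N_{k+1})$ supported in $B(x,L'r_k)$, with $|b|\le L'|c|$.
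\end{lem}

\begin{proof}
The closed smooth form $\Phi_k^*c$ has compact support in $B=B(x,(L+2)r_k)$. Let $B'$ be the concentric ball $\Lambda$ times larger. Poincar\'e duality identifies $H^q_c(B)\to H^q_c(B')$ with $H_{n-q}(B)\to H_{n-q}(B')$, which is zero for $q<n$ by~\eqref{E:LC}. For $q=n$, the class of $\Phi_k^*c$ vanishes because $B$ is connected and the integral is zero. Thus $\Phi_k^*c=d\beta$ with $\beta$ smooth and compactly supported in $B'$. For $q=0$ this means $\Phi_k^*c=0$.

Let $S$ be the set of $(q-1)$-simplices of $N_{k+1}$ with all vertices in $B''=B(x,(\Lambda(L+2)+4)r_k)$. We claim that $s^*c$ is the coboundary of a cochain vanishing outside $S$. By linear algebra, it suffices to show that $s^*c(y)=0$ for every $q$-chain $y$ whose boundary involves no simplex of $S$.

For such a chain, \eqref{E:g} shows that $g_{k+1}(\partial y)$ misses $B'$. Hence
\begin{equation}\label{E:zero}
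\int_{g_{k+1}y}\Phi_k^*c=\int_{g_{k+1}\partial y}\beta=0 .
\end{equation}
For a simplex $\sigma$ of $N_{k+1}$ of dimension at most $n+1$, let $\Sigma(\sigma)\subset V_k$ consist of the vertices of $s(\sigma)$ and of all $a$ such that $\varphi_a$ is nonzero somewhere on $g_{k+1}(\tau)$ for some face $\tau\subseteq\sigma$. By the choice of $\kappa$, these points lie within $3r_k$ of each vertex of $\sigma$. So $\Sigma(\sigma)$ spans a simplex of $N_k$, and it increases with $\sigma$.

Order the vertices of $N_{k+1}$, so that $s_*\sigma$ is an affine singular simplex. The chain maps $\Phi_{k*}g_{k+1}$ and $s_*$ are both carried by the convex sets spanned by the $\Sigma(\sigma)$. The acyclic carrier theorem gives
\[
\Phi_{k*}g_{k+1}-s_*=\partial P+P\partial,
\]
where $P\sigma$ is a smooth chain in the simplex $\Sigma(\sigma)$. The form $\omega_c$ is closed on every simplex. It vanishes on $\Sigma(\tau)$ whenever $\tau$ has a vertex outside $B''$. Consequently
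\[
\int_{g_{k+1}y}\Phi_k^*c-s^*c(y)=\int_{\partial Py}\omega_c+\int_{P\partial y}\omega_c=0 .
\]
Together with~\eqref{E:zero}, this proves the claim.

Finally, $\delta b=s^*c$ is a solvable linear system for the values of $b$ on $S$. Its coefficients are $0,\pm1$, and by~\eqref{E:AR} the numbers of unknowns and of nontrivial equations are bounded in terms of $L$ and the data. Only finitely many matrices occur, so some solution satisfies $|b|\le L'|c|$.
\end{proof}

\subsection{A uniform homotopy formula}\label{SS:homotopy}

\begin{theorem}\label{T:homotopy}
There is $r_0>0$, depending only on the data, with the following property. Let $M\in\cM$ and $r\le r_0$. Let $V$ be an $r$-net with complex $N$, and let $\Phi$ be given by~\eqref{E:partition}. Then there are linear maps
\[
J\colon L^2\Omega^p(M)\to C^p(N),\qquad K\colon L^2\Omega^p(M)\to L^2\Omega^{p-1}(M)
\]
such that, with $R=\Phi^*J$:
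\begin{enumerate}[label={\rm(\alph*)}]
\item $|J\alpha|\le Cr^{p-n/2}\|\alpha\|$, $\|R\|\le C$ and $\|K\|\le Cr$. The operator $R$ has an integral kernel bounded by $Cr^{-n}$.
\item If $\alpha\in\dom d$, then $\delta J\alpha=Jd\alpha$, $K\alpha\in\dom d$, and
\begin{equation}\label{E:homotopy}
\alpha=R\alpha+dK\alpha+Kd\alpha .
\end{equation}
In particular, $dR\alpha=Rd\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume until Step 5 that $M$ is oriented, and use the notation of Subsection~\ref{SS:cocycles} with $V_0=V$. Let $\cK_k$ be the complex of subsets of the disjoint union $V_k\sqcup V_{k+1}$ of diameter at most $6r_k$. It contains $N_k$ and $N_{k+1}$, and $\Phi_k,\Phi_{k+1}$ are contiguous as maps into $\cK_k$. The \emph{level} of a simplex of $\bigcup_k\cK_k$ is the least $k$ for which it has a vertex in $V_k$. A simplex of level $k$ has diameter at most $6r_k/\kappa$, and its faces have level $k$ or $k+1$.

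\begin{enumerate}[wide=0em,label=\emph{Step} \arabic*:,itemsep=.5em]
\item To each oriented $p$-simplex $\sigma$ of level $k$, with $p\le n+1$, we attach a cochain
\[
\theta(\sigma)\in C^{n-p}(N_{k+2p+1}),
\]
of norm at most $C$ and supported within $Cr_k$ of $\sigma$. We use the same symbol for its pullbacks by iterates of $s$, and extend $\theta$ linearly. We require that $\theta(a)$ be a cocycle of integral one for each vertex $a$, and that
\begin{equation}\label{E:theta}
\delta\theta(\sigma)=\theta(\partial\sigma).
\end{equation}
For vertices, use Lemma~\ref{L:unit}. Suppose $\theta$ is defined in dimensions less than $p$. The cochains attached to the faces of $\sigma$ can all be pulled back to $N_{k+2p}$. There $\theta(\partial\sigma)$ is a cocycle of degree $n-p+1$, with integral zero if $p=1$. Its norm is at most $C$, and it is supported in a ball of radius $Cr_k=C\kappa^{-2p}r_{k+2p}$. Lemma~\ref{L:fill} provides $\theta(\sigma)$. For $p=n+1$, it says that the pullback of $\theta(\partial\sigma)$ is zero, so $\theta(\sigma)=0$ satisfies~\eqref{E:theta}. The induction has $n+1$ steps, so all constants, and the required bound on $r$, depend only on the data.

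\item Put $m=2n+4$, $\epsilon_0=1$ and $\epsilon_{p+1}=(-1)^{n-p}\epsilon_p$. For $l\in\{k+m,k+m+1\}$ and a $p$-form $\alpha$, define cochains on $\cK_k$, of degrees $p$ and $p-1$, by
\[
J_l\alpha(\sigma)=\epsilon_p\int_M\Phi_l^*\theta(\sigma)\wedge\alpha,\qquad
T_l\alpha(\tau)=\epsilon_p\int_MG_l\theta(\tau)\wedge\alpha .
\]
If $\alpha\in\dom d$ and $\gamma$ is a smooth form of degree $n-p-1$, Stokes' theorem reads
\[
\epsilon_p\int_M d\gamma\wedge\alpha=\epsilon_{p+1}\int_M\gamma\wedge d\alpha .
\]
Combining it with~\eqref{E:theta} and~\eqref{E:refine}, we obtain
\begin{equation}\label{E:JT}
\delta J_l=J_ld,\qquad J_{k+m+1}-J_{k+m}=\delta T_{k+m}+T_{k+m}d
\end{equation}
on $\dom d$. By~\eqref{E:Wbound}, the $(n-p)$-forms $\Phi_l^*\theta(\sigma)$ and $G_l\theta(\tau)$ are bounded by $Cr_k^{p-n}$. They are supported within $Cr_k$ of $\sigma$ and $\tau$ respectively.

\item Let $H_k$ be the operator~\eqref{E:prism} for the pair $\Phi_k,\Phi_{k+1}$, and set
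\[
R_k=\Phi_k^*J_{k+m},\qquad K_k=H_kJ_{k+m+1}+\Phi_k^*T_{k+m}.
\]
On $\dom d$ we have $dR_k=R_kd$. By~\eqref{E:prism} and~\eqref{E:JT},
\begin{equation}\label{E:step}
R_{k+1}-R_k=(\Phi_{k+1}^*-\Phi_k^*)J_{k+m+1}+\Phi_k^*(J_{k+m+1}-J_{k+m})=dK_k+K_kd .
\end{equation}
Step 2 and~\eqref{E:Wbound} show that $R_k$ and $K_k$ have kernels bounded by $Cr_k^{-n}$ and $Cr_k^{1-n}$, which vanish when $|xy|>Cr_k$. The Schur test and~\eqref{E:AR} yield
\begin{equation}\label{E:Schur}
\|R_k\|\le C,\qquad\|K_k\|\le Cr_k,\qquad\|R_k(f\alpha)-fR_k\alpha\|\le Cr_k\operatorname{Lip}(f)\|\alpha\| .
\end{equation}

\item We show by induction on $p$ that $R_k\alpha\wto\alpha$ for every $\alpha\in L^2\Omega^p(M)$. By~\eqref{E:Schur}, it suffices to consider smooth forms. Each $\theta(a)$ has integral one, so $R_k1=1$, and the last inequality in~\eqref{E:Schur} settles $p=0$. A smooth form of degree $p\ge1$ is a finite sum of terms $f\,d\beta$ with $f,\beta$ smooth. The sequence $R_kd\beta=dR_k\beta$ is bounded, and $R_k\beta\wto\beta$ by induction. Hence $R_kd\beta\wto d\beta$, and~\eqref{E:Schur} gives $R_k(f\,d\beta)\wto f\,d\beta$.

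Now take $J=J_m$ on $N_0$, so that $R=R_0$, and let $K=\sum_{k\ge0}K_k$. The series converges in norm, and (a) holds. Summing~\eqref{E:step} gives
\[
d\sum_{k<j}K_k\alpha=R_j\alpha-R\alpha-\sum_{k<j}K_kd\alpha .
\]
Let $j\to\infty$. Since the graph of $d$ is weakly closed, (b) follows.

\item If $M$ is not orientable, let $\pi\colon\widetilde M\to M$ be the orientation cover. By~\eqref{E:LC}, balls of radius $1/\Lambda$ are evenly covered. Thus $\widetilde M$ satisfies~\eqref{E:LC} and~\eqref{E:AR} with controlled constants. For small $r$, the set $\pi^{-1}(V)$ is an $r$-net, each simplex of $N$ has exactly two lifts, and each $\varphi_a\circ\pi$ is the sum of the two corresponding functions~\eqref{E:partition} on $\widetilde M$. Construct $\widetilde J,\widetilde K$ on $\widetilde M$. Let $J\alpha(\sigma)$ be the mean of $\widetilde J\pi^*\alpha$ over the two lifts of $\sigma$, and let $K=\frac12\pi_*\widetilde K\pi^*$, where $\pi_*$ sums over the sheets. Then $R=\frac12\pi_*\widetilde R\pi^*$, and (a) and (b) descend to $M$.\qedhere
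\end{enumerate}
\end{proof}

Pairing~\eqref{E:homotopy} with $\alpha$ gives the inequality behind all our compactness statements:
\begin{equation}\label{E:key}
\|\alpha\|^2\le(R\alpha,\alpha)+Cr\|\alpha\|\,Q(\alpha)^{1/2},\qquad\alpha\in\dom d\cap\dom d^* .
\end{equation}

\begin{cor}\label{C:bounds}
For $M\in\cM$ we have $\lambda^p_k(M)\ge ck^{2/n}$ when $k\ge C$, and every nonzero eigenvalue is at least $c$.
\end{cor}

\begin{proof}
The rank of $R$ is at most the number of simplices of $N$, hence at most $Cr^{-n}$. On the orthogonal complement of its range, \eqref{E:key} gives $Q(\alpha)\ge cr^{-2}\|\alpha\|^2$. The first claim follows from the min--max principle.

For the second, fix $r=r_0$ and $\alpha\in\dom d$. Only finitely many complexes $N$ occur, so there is a cocycle $z$ with $|J\alpha-z|\le C|\delta J\alpha|\le C\|d\alpha\|$. By~\eqref{E:homotopy}, $\alpha$ is within $C\|d\alpha\|$ of the closed form $\Phi^*z+dK\alpha$. This bounds the eigenvalues on coexact forms from below. Every nonzero eigenvalue occurs on coexact forms of some degree.
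\end{proof}

The corollary is needed only for parts (iv) and (v) of Theorem~\ref{T:main}. For the question of such lower bounds, see~\cite{CoCo90,Lot04}.

\subsection{Convergence of the exterior derivative and compactness}\label{SS:compact}

We return to the sequence $M_i\to X$.

\begin{prop}\label{P:compact}
Let $\alpha_i\in L^2\Omega(M_i)$ and $\alpha_i\wto\alpha$.
\begin{enumerate}[label={\rm(\alph*)}]
\item If $\alpha_i\in\dom d^*$ and $\sup_i\|d^*\alpha_i\|<\infty$, then $\alpha\in\dom d^*$ and $d^*\alpha_i\wto d^*\alpha$.
\item If $\alpha_i\in\dom d$ and $\sup_i\|d\alpha_i\|<\infty$, then $\alpha\in\dom d$ and $d\alpha_i\wto d\alpha$.
\item If $\sup_iQ_i(\alpha_i)<\infty$, then $\alpha_i\to\alpha$ in norm.
\end{enumerate}
\end{prop}

\begin{proof}
In each part it suffices to prove that every subsequence has a further subsequence with the stated property. We may assume that all the bounded quantities, including $\|\alpha_i\|$, are at most one.

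(a) Suppose $d^*\alpha_i\wto\gamma$. Let $\beta$ be a Lipschitz form with admissible sequence $\beta_i$. The identity $(\alpha_i,d\beta_i)=(d^*\alpha_i,\beta_i)$ passes to the limit and gives $(\alpha,d\beta)=(\gamma,\beta)$. Lipschitz forms are a core for $d$, so $\gamma=d^*\alpha$.

(b) Suppose $d\alpha_i\wto\gamma$, and fix $r\le r_0$. Choose a maximal $3r/4$-separated set $V\subset X$, and for each $a\in V$ choose points $a_i\in M_i$ converging to $a$. For large $i$ these form an $r$-net. The functions $\varphi_{a,i}$ given by~\eqref{E:partition} are smooth functions of finitely many distance functions, so they converge strongly. Let $R_i,K_i$ now denote the operators of Theorem~\ref{T:homotopy} on $M_i$ for this net.

The form $R_i\alpha_i$ is a linear combination of the finitely many admissible sequences
\[
\varphi_{a_0,i}\,d\varphi_{a_1,i}\wedge\dots\wedge d\varphi_{a_p,i},\qquad a_0,\dots,a_p\in V,
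\]
with coefficients bounded independently of $i$. Along a subsequence the coefficients converge. Hence there is a Lipschitz form $\alpha^r$ on $X$ such that
\begin{equation}\label{E:alphar}
R_i\alpha_i\to\alpha^r,\qquad R_id\alpha_i=dR_i\alpha_i\to d\alpha^r
\end{equation}
in norm. In particular $\|\alpha^r\|+\|d\alpha^r\|\le C$. By a diagonal argument, \eqref{E:alphar} holds simultaneously for a sequence of radii tending to zero.

Let $\tau,\tau_i$ be as in Lemma~\ref{L:test}. Formula~\eqref{E:homotopy}, applied to $\alpha_i$ and to $d\alpha_i$, gives
\begin{align*}
(\alpha_i-R_i\alpha_i,\tau_i)&=(K_i\alpha_i,d^*\tau_i)+(K_id\alpha_i,\tau_i),\\
(d\alpha_i-R_id\alpha_i,\tau_i)&=(K_id\alpha_i,d^*\tau_i).
\end{align*}
Letting $i\to\infty$, we find
\[
|(\alpha-\alpha^r,\tau)|+|(\gamma-d\alpha^r,\tau)|\le Cr\,(C_\tau+\|\tau\|).
\]
Since $\mathcal T$ is dense, $\alpha^r\wto\alpha$ and $d\alpha^r\wto\gamma$ as $r\to0$. The graph of $d$ on $X$ is weakly closed, so $\alpha\in\dom d$ and $d\alpha=\gamma$.

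(c) Keep the notation of (b). By~\eqref{E:key} and~\eqref{E:alphar},
\[
\limsup_i\|\alpha_i\|^2\le(\alpha^r,\alpha)+Cr .
\]
The right side tends to $\|\alpha\|^2$ as $r\to0$. Together with weak convergence, this gives norm convergence.
\end{proof}

\subsection{Mosco convergence and convergence of the spectrum}\label{SS:Mosco}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Let $E$ act on $p$-forms as multiplication by $(-1)^p$. Let $A_i$ and $A$ denote $d+d^*+E$ on $M_i$ and on $X$. Since $E$ anticommutes with $d+d^*$, we have
\begin{equation}\label{E:A}
A^2=\Delta_X+1,\qquad\|A\alpha\|^2=\|\alpha\|^2+Q_X(\alpha),
\end{equation}
and likewise for $A_i$. These self-adjoint operators are therefore invertible. We claim that
\begin{equation}\label{E:cc}
\beta_i\wto\beta\quad\Longrightarrow\quad A_i^{-1}\beta_i\to A^{-1}\beta\ \text{ in norm}.
\end{equation}
By~\eqref{E:A}, the forms $\alpha_i=A_i^{-1}\beta_i$ have bounded norm and bounded energy. Proposition~\ref{P:compact} shows that each subsequence has a further subsequence converging in norm to some $\alpha\in\dom A$ with $A\alpha=\beta$. This proves~\eqref{E:cc}. The same holds along any subsequence of the manifolds.

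To see that $A^{-1}$ is compact, let $\beta_j\wto0$. Applying~\eqref{E:cc} to constant sequences, choose increasing indices $i(j)$ with $\|A_{i(j)}^{-1}\beta_j-A^{-1}\beta_j\|<1/j$. Then~\eqref{E:cc} gives $A^{-1}\beta_j\to0$.

Next, if $\|A_i^{-1}-A^{-1}\|$ did not tend to zero, there would be a subsequence and weakly convergent unit vectors $\beta_i$ with $\|(A_i^{-1}-A^{-1})\beta_i\|$ bounded below. This contradicts~\eqref{E:cc} and the compactness of $A^{-1}$. Taking squares proves (i) and the norm convergence in (ii). The resolvents and the maps $U_i$ preserve degrees, so (iii) follows from the min--max principle.

The lower bound in Mosco convergence follows from Proposition~\ref{P:compact}(a),(b). If $Q_X(\alpha)<\infty$, put $\alpha_i=A_i^{-1}A\alpha$. Then $\alpha_i\to\alpha$, and $Q_i(\alpha_i)\to Q_X(\alpha)$ by~\eqref{E:A}. This completes (ii).

By Corollary~\ref{C:bounds}, an eigenvalue $\lambda^p_k(M_i)$ that tends to zero equals zero for large $i$. So (iii) and the Hodge theorem on $M_i$ give (iv). Finally, (v) follows from (iii), the bound $\lambda^p_k(M_i)\ge ck^{2/n}$ for $k\ge C$, and dominated convergence.
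\end{proof}

\section{Limits under a lower sectional curvature bound}\label{S:sec}

\subsection{Uniqueness of the exterior derivative}

On a singular space, different conditions at the singular set can lead to different Hodge Laplacians. We show that this does not happen here.

Let $U\subset X$ be open and locally bi-Lipschitz equivalent to open subsets of $\mathbb R^n$. Let $d_{\min}$ be the closure of $d$ on Lipschitz forms with compact support in $U$. Let $d_{\max}$ be the distributional exterior derivative on $U$, defined on those $L^2$ forms for which it belongs to $L^2$.

\begin{prop}\label{P:unique}
Let $X$ be as in Theorem~\ref{T:main}. Suppose that $X\setminus U$ has zero capacity: there are Lipschitz functions $0\le\chi_j\le1$, compactly supported in $U$, with $\chi_j\to1$ almost everywhere on $X$ and $\|d\chi_j\|\to0$. Then $d_{\min}=d=d_{\max}$.
\end{prop}

\begin{proof}
Clearly $d_{\min}\subset d\subset d_{\max}$. A Lipschitz form $\beta$ is bounded, so $\chi_j\beta\to\beta$ in the graph norm. Thus $d_{\min}=d$.

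Let $\beta\in\dom d_{\max}$. It remains to prove that
\begin{equation}\label{E:parts}
(d_{\max}\beta,\alpha)=(\beta,d^*\alpha)\qquad\text{for all }\alpha\in\dom d^*,
\end{equation}
for then $\beta\in\dom d^{**}=\dom d$. A partition of unity and mollification in charts show that $\chi_j\beta\in\dom d_{\min}$. Hence
\[
(\chi_jd_{\max}\beta,\alpha)+(d\chi_j\wedge\beta,\alpha)=(\chi_j\beta,d^*\alpha).
\]
If $\alpha$ is bounded, the second term is at most $\|d\chi_j\|\,\|\beta\|\,\|\alpha\|_{L^\infty}$ in absolute value. So~\eqref{E:parts} holds for bounded $\alpha\in\dom d^*$.

Now let $Q_X(\alpha)<\infty$. Choose $\alpha_i\to\alpha$ with $Q_i(\alpha_i)$ bounded, and let $R_i,K_i$ be the operators of Theorem~\ref{T:homotopy} on $M_i$ at a scale $r$. Their adjoints satisfy $d^*R_i^*\alpha_i=R_i^*d^*\alpha_i$. Let $\xi^r$ be a subsequential weak limit of $R_i^*\alpha_i$. By Proposition~\ref{P:compact}(a), $\xi^r\in\dom d^*$, and $\|\xi^r\|+\|d^*\xi^r\|$ is bounded independently of $r$.

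Let $\gamma$ be a Lipschitz form with admissible sequence $\gamma_i$. The kernel bound for $R_i$ and~\eqref{E:adm} give $|(\xi^r,\gamma)|\le Cr^{-n}\|\alpha\|\,\|\gamma\|_{L^1}$. Hence $\xi^r$ is bounded and satisfies~\eqref{E:parts}. Moreover, \eqref{E:homotopy} gives
\[
(\alpha_i-R_i^*\alpha_i,\gamma_i)=(d^*\alpha_i,K_i\gamma_i)+(\alpha_i,K_id\gamma_i),
\]
so $(\alpha-\xi^r,\gamma)=O(r)$. Thus $\xi^r\wto\alpha$ as $r\to0$. Since the graph of $d^*$ is weakly closed, also $d^*\xi^r\wto d^*\alpha$, and~\eqref{E:parts} holds for $\alpha$.

Finally, forms of finite energy are a core for $d^*$, because $e^{-t\Delta_X}$ commutes with $d^*$. This proves~\eqref{E:parts} in general.
\end{proof}

\subsection{Spectral convergence to the Alexandrov limit}

\begin{theorem}\label{T:sec}
Let $M_i$ be closed connected Riemannian $n$-manifolds with sectional curvature at least $-1$, diameter at most $D$ and volume at least $v>0$, converging to an Alexandrov space $X$. Let $U\subset X$ be the set of $(n,\varepsilon)$-strained points, for a sufficiently small $\varepsilon>0$. Then:
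\begin{enumerate}[label={\rm(\roman*)}]
\item $d_{\min}=d_{\max}$ on $U$, and the resulting differential form Laplacian is $\Delta_X$;
\item all conclusions of Theorem~\ref{T:main} hold. In particular, $\Delta_X$ has discrete spectrum and
\[
\lim_{i\to\infty}\lambda^p_k(M_i)=\lambda^p_k(X)\qquad\text{for all }0\le p\le n,\ k\ge1 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Part (ii) follows from Remark~\ref{R:GP} and Theorem~\ref{T:main}. By~\cite{BGP92}, the set $U$ is open, contains all regular points, and is locally bi-Lipschitz to open subsets of $\mathbb R^n$. No tangent cone of $X$ is a half-space~\cite{CC97}, so $X$ has empty boundary. The singular set of an Alexandrov space without boundary has zero capacity~\cite{KMS01}. Thus the compact set $X\setminus U$ has zero capacity, and Proposition~\ref{P:unique} gives (i).
\end{proof}

\begin{remark}
The Laplacian of~\cite{Lot18} is built from the distributional exterior derivative on the strained part of $X$. By (i), it coincides with $\Delta_X$. For noncollapsed limits of closed manifolds, its resolvent is therefore compact without any bi-Lipschitz hypothesis at the singular points.
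\end{remark}

\subsection{Failure without local contractibility}

Condition~\eqref{E:LC} cannot be removed from Theorem~\ref{T:main}. The Kummer construction gives Ricci-flat metrics on the K3 surface that converge without collapse to the flat orbifold $X=\mathbb T^4/\{\pm1\}$; see~\cite{Don12}. The definition of $\Delta_X$ in Section~\ref{S:setup} did not use~\eqref{E:LC}, so it applies to this limit.

Lipschitz forms on $X$ lift to invariant Lipschitz forms on $\mathbb T^4$. Conversely, a smooth invariant form can be cut off near the sixteen fixed points with arbitrarily small error in the graph norm of $d$, and it then descends to a Lipschitz form on $X$. So $\Delta_X$ is the restriction of the Hodge Laplacian of $\mathbb T^4$ to invariant forms. Its kernel in degree two has dimension $6$, whereas the K3 surface has $b_2=22$. Hence $\lambda^2_7(M_i)=0$ for every $i$, while $\lambda^2_7(X)>0$.

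\end{document}
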